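# Cohomology at infinity of hyperbolic groups: Epstein's question and non-free dualizing modules

Claude

*Autonomous unpublished manuscript*

**Abstract.** Epstein asked whether the Čech cohomology of the boundary of a hyperbolic group can be computed. We show that it is a computable module in degree 1, while in degree 2 even its vanishing is undecidable. We also construct a hyperbolic duality group whose dualizing module is not free abelian, answering a question of Kropholler.

## 1. Introduction

Modules are right modules, and R denotes ℤ or a field. If G has a finite classifying space with universal cover X, then H\*(G;RG) = H\*_c(X;R), and cd_R G is the top degree in which this is nonzero. For G torsion-free hyperbolic, Bestvina and Mess [BM] proved that

$$\check H^{i}(\partial G;R)\cong H^{i+1}(G;RG),\qquad \dim\partial G=\operatorname{cd}G-1,$$

where Čech cohomology is reduced.

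### The problems and previous results

**Epstein's question** [Be1, Q 1.18]. *Is there an algorithm that computes Ȟ\*(∂G) for a hyperbolic group G?*

Connectedness of ∂G is decidable, by Gerasimov and by Dahmani–Groves [DG]. Barrett [Ba1] answered a relative version positively, for free groups relative to cyclic subgroups. In that setting he computes finite module presentations of the cohomology and decides whether it vanishes.

**Kropholler's question** [WW, Question 4]. *Is there a Bieri–Eckmann duality group whose dualizing module is not free abelian?*

A group with a finite classifying space is a duality group of dimension n exactly when H\*(G;ℤG) is torsion-free and concentrated in degree n. Its dualizing module is then Hⁿ(G;ℤG) [BE].

This is a semistability question. By Geoghegan and Mihalik, Hⁿ(G;ℤG) modulo torsion is free abelian exactly when the (n−1)-st homology at infinity is semistable [Ge, §13.3]. For hyperbolic groups, H²(G;ℤG) is free abelian, by [BM, Bo1, Sw]. For Coxeter groups, Davis's formula [D1] gives freeness modulo torsion in all degrees.

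### New results

Call a ℤG-module *computable* if its elements are represented by a decidable set of words, addition and the G-action are computable, and equality is decidable.

**Theorem A.** *Consider torsion-free hyperbolic groups G, given by finite presentations.*

1. *No algorithm decides whether Ȟ²(∂G;ℤ) = 0. No algorithm computes dim ∂G or cd G, even given that cd G ∈ {2,3}.*
2. *For some G, the module Ȟ²(∂G;ℤ) is not isomorphic to a computable module.*
3. *For some G, the module Ȟ¹(∂G;ℤ) is not finitely generated.*
4. *There is an algorithm that produces a computable module isomorphic to Ȟ¹(∂G;ℤ).*

So Epstein's question has a negative answer, whether "compute" means deciding vanishing, giving a computable module, or giving a finite presentation. By (4), degree 2 in (2) cannot be replaced by degree 1.

**Theorem B.** *There is a hyperbolic duality group of dimension 3 whose dualizing module has ℤ[1/2] as a direct summand, as an abelian group. In particular, its second homology at infinity is not semistable.*

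Dimension 3 is the least possible for a hyperbolic group. Products with ℤᵏ answer Kropholler's question in every dimension at least 3.

**Theorem C.** *There is a torsion-free hyperbolic group G with cd_ℚ G = 3 and cd_{𝔽_p} G = 2 for every prime p.*

Dranishnikov [Dr2] proved that a group with a finite classifying space has the same dimension over ℚ and over the localization ℤ_(p), for almost all p. Theorem C shows that the analogue for 𝔽_p can fail at every prime.

### Method

Geoghegan and Swenson [GS, §5], extending an argument of [BM], study a failure to push loops towards infinity by *re-centring*. They translate the failures back to a compact set and pass to a limit, in which the base point becomes a weak cut point of the boundary. (Barrett [Ba2] uses a similar limit for local simple connectivity.) In Section 2 we use re-centring to obtain a finite, checkable certificate of semistability. This proves A(4).

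One degree higher, no cut point theorem excludes a failure of semistability, and we prescribe one. The simplest choice is periodic along a line: surround the line with the bi-infinite mapping telescope of the degree-two map of the circle. Davis's reflection trick [D2, Ch. 11] then builds a group around this configuration. Replacing the line by a hyperbolic group lets us prescribe any finitely presented module.

## 2. Re-centring and degree one

Let G be torsion-free, one-ended and hyperbolic. Hyperbolicity constants are computable [Pa], so we can compute a contractible Rips complex X. Its 1-skeleton is a Cayley graph, with metric d. Put |x| = d(1,x), and let X_n be the full subcomplex on the vertices with |x| ≥ n.

A *certificate* is a triple of positive integers (C,T,N) such that:

- **(a)** Every vertex x has a vertex x′ with d(x,x′) ≤ T and |x′| ≥ |x|+C+1.
- **(b)** Any vertices x,y of X_N with d(x,y) ≤ 2T+1 are joined by an edge path of length at most N on which |·| ≥ min(|x|,|y|) − C.

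Condition (b) is a form of the Bestvina–Mess condition ‡, which was used algorithmically in [DG].

**Lemma 2.1.** *A certificate exists and can be found algorithmically.*

*Proof.* There is an integer λ ≥ 1 such that, for all vertices p and x, some geodesic ray from p has a vertex within λ of x [BM, §3]. So (a) holds with C = λ and T = 3λ+1.

Suppose that (b) fails for every N, at a pair x_N, y_N. Translate by p_N = x_N⁻¹, and put h_N = d(p_N,·) − d(p_N,1). After passing to a subsequence:

- p_N y_N is a fixed vertex y;
- p_N converges to some c ∈ ∂G;
- h_N converges pointwise on vertices to an integer-valued 1-Lipschitz function h.

Call a bi-infinite geodesic γ *ascending* if γ(−∞) = c and h(γ(k)) = k for all k ∈ ℤ. Rays from the points p_N that meet a fixed ball subconverge, when parametrized by h_N, to an ascending geodesic. Hence every ξ ≠ c is the forward endpoint of an ascending geodesic. There are also ascending geodesics α and β passing within λ of 1 and y respectively.

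Choose Δ so that ideal triangles and bigons are Δ-slim. Fix an integer k ≥ max(h(1),h(y)) + λ + 2Δ. Let γ and γ′ be ascending, with γ′(∞) sufficiently close to γ(∞). The third side of the ideal triangle they span is far from γ(k), or absent. So γ(k) is within Δ of γ′. Since h is 1-Lipschitz, d(γ(k),γ′(k)) ≤ 2Δ.

It follows that the component of the subgraph {h ≥ k−2Δ} containing γ(k) depends only on γ(∞). It is a locally constant function on ∂G∖{c}. This space is connected, by the cut point theorem [Bo1, Sw]. So α(k) and β(k) lie in the same component.

Now travel from 1 to α, up α to α(k), across to β(k), down β, and then to y. On this finite path, h ≥ min(h(1),h(y)) − λ. For large N, the path has length at most N and h_N = h on it. Translating back contradicts the choice of x_N, y_N. So a certificate exists.

To find one, compute a shortlex automatic structure for G [E+]. For fixed g ∈ G and j ∈ ℤ, the normal forms of the elements x with |xg|−|x| = j form a regular language, and an automaton for it is computable. For a given triple, (a) and (b) assert that certain finite Boolean combinations of these languages and the languages {|x| ≥ j} are empty. This is decidable, so we can test triples in turn. ∎

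**Proof of Theorem A(4).** First let G be one-ended. Elements of Ȟ¹(∂G) = H²_c(X) are represented by finitely supported 2-cocycles. The cocycle condition is decidable, and the module operations are computable. It remains to decide whether a cocycle φ equals δψ for some finitely supported ψ.

Find a certificate. Define a chain map F on the 1-skeleton of X_N as follows. Send x to a vertex x′ given by (a), and send an edge xy to a path from x′ to y′ given by (b). For n ≥ N, the map F sends 1-cycles in X_n to 1-cycles in X_{n+1}.

An edge xy, its image, and chosen geodesics [x,x′] and [y,y′] form a loop of length at most 2T+N+1. By searching for fillings, compute ρ such that every loop of at most this length through a vertex x bounds a 2-chain within distance ρ of x. Choose n ≥ N such that every vertex in the support of φ has |·| < n−ρ. Then, for every 1-cycle z in X_n, the cycle z−Fz bounds a chain disjoint from the support of φ.

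Suppose φ = δψ with ψ finitely supported. For every 1-cycle z in X_n,

$$\psi(z)=\psi(Fz)=\psi(F^2z)=\cdots=0.$$

So ψ agrees on X_n with δf, for some function f on the vertices of X. The cochain ψ−δf has coboundary φ and is supported on the finitely many edges outside X_n. Thus [φ] = 0 exactly when an explicit finite system of linear equations has an integer solution. This is decidable.

For general torsion-free G, compute the Grushko decomposition [DG], with one-ended factors G_i. Then

$$H^2(G;\mathbb ZG)\cong\bigoplus_i H^2(G_i;\mathbb ZG_i)\otimes_{\mathbb ZG_i}\mathbb ZG.$$

Normal forms in free products make this a computable module. ∎

## 3. A hyperbolic reflection construction

A simplicial complex is *flag-no-square* if it is flag and has no induced 4-cycle. Every simplicial 2-complex has an explicit flag-no-square linear subdivision, with new vertices inside each triangle ([Dr1]; see also [PŚ]). We call it the *special subdivision*.

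Fix the following data:

- an infinite hyperbolic group H with a finite aspherical presentation complex B;
- a finite connected flag-no-square 2-complex Y;
- a map Y → B that is surjective on π₁ and cellular on the barycentric subdivision of Y.

Let K be the universal cover of the mapping cylinder of Y → B. It is a contractible 3-complex on which H acts freely and cocompactly. Let L ⊂ K be the preimage of Y, with the triangulation lifted from Y, and let S be its vertex set.

The complex L is connected and locally finite. It is flag-no-square, because cliques and 4-cycles project injectively to Y, and the simplices filling their images lift.

Let W be the right-angled Coxeter group generated by the involutions s ∈ S, with adjacent vertices commuting. Put Γ = W ⋊ H. This is a graph-wreath product in the sense of [KM].

Let V be the vertex set of Y. Define χ: Γ → (ℤ/2)^V by killing H and sending each s ∈ S to the basis vector of its image in Y. Set

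$$G=\ker\chi .$$

Then G has finite index in Γ and retracts onto H.

A presentation of G is computable from the data. To present Γ, add to the presentation of H one involution s_i for each vertex of Y. Then add one relation [s_i, hs_jh⁻¹] = 1 for each edge of Y, where the word h is read from the map Y → B. Now apply Reidemeister–Schreier.

### Hyperbolicity

Oyakawa [Oy] proves hyperbolicity results for graph-wreath products over graphs of large girth. Our graphs contain triangles, so we give a direct proof.

**Proposition 3.1.** *G is hyperbolic.*

*Proof.* Let Σ be the Cayley graph of (W,S). The group Γ acts on Σ with finitely many edge orbits and finite edge stabilizers. The vertex stabilizers are the conjugates of H.

We show that Σ is hyperbolic and *fine*, meaning that each edge lies in finitely many embedded cycles of each length. Then Γ is hyperbolic relative to H, by Bowditch's definition [Bo2]. Since H is hyperbolic, so is Γ [Os, Cor. 2.41], and hence so is G.

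*Fineness.* Let T be the set of labels on an embedded cycle of length n. If T induced a disconnected subgraph of L, then ⟨T⟩ would split as the corresponding free product. An embedded cycle would lie in a coset of one factor, and so could not use every label in T. Hence T is connected. Since |T| ≤ n and L is locally finite, only finitely many such cycles contain a given edge.

*Hyperbolicity.* The graph Σ is the 1-skeleton of the Davis complex, which is a CAT(0) cube complex. The distance between two vertices is the number of hyperplanes separating them. Each hyperplane has a label in S, and crossing hyperplanes have distinct adjacent labels.

Take four vertices. For each of their three partitions into two pairs, consider the family of hyperplanes inducing that partition. Let the sizes of these families be a ≥ b ≥ c. The three distance sums in the four-point condition are

$$e+2(a+b),\qquad e+2(a+c),\qquad e+2(b+c),$$

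where e counts the hyperplanes separating one vertex from the other three. The two largest sums differ by at most 2b, so it suffices to prove b ≤ 3.

Hyperplanes from different families cross, since all four quadrants they determine are nonempty. So the label sets of the two largest families are disjoint and completely joined in L. As L has no induced 4-cycle, one of these two sets is a clique.

The corresponding family consists of the hyperplanes separating the convex hulls of two pairs of vertices. These are exactly the hyperplanes crossed by a shortest edge path between the hulls. That path spells a geodesic word in at most three commuting involutions, so it has length at most 3. Hence b ≤ 3. ∎

### Cohomology

For s ∈ S, let K_s be the closed star of s in the barycentric subdivision of L. Equivalently, K_s is the set of points of L whose s-coordinate is maximal. For T ⊂ S put K^T = ⋃_{s∈T} K_s. In particular, K^S = L.

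Shrinking the coordinates outside T deformation retracts K^T onto the full subcomplex on T. Identify a closed simplex σ of L with its vertex set. Then K^σ is contractible. Also, the inclusion K^{S−σ} ⊂ L∖σ is a homotopy equivalence, since both spaces deformation retract onto the full subcomplex on S−σ.

For x ∈ K let S(x) = {s : x ∈ K_s}. This set is a simplex or is empty. Write W_T = ⟨T⟩, and define

$$U=(W\times K)/\!\sim,\qquad (v,x)\sim(v',x)\iff v^{-1}v'\in W_{S(x)}.$$

This is a locally finite 3-complex. The group Γ acts on it cocompactly by (w,h)[v,x] = [w·h(v), hx]. Point stabilizers are conjugates of the groups W_{S(x)}, on which χ is injective. So G acts freely.

Let ℓ be word length in W, and put In(w) = {s : ℓ(ws) < ℓ(w)}. For w ≠ 1, this set is a simplex, and w is the unique longest element of wW_{In(w)} [D2, Ch. 4].

Build U by adding the copies wK in order of length. Each new copy of the contractible complex K is attached along the contractible subcomplex K^{In(w)}. Thus U is contractible. So **G is torsion-free and has a finite 3-dimensional classifying space.**

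The next formula is due to Davis [D1]. Our chamber K is noncompact, so we include the proof, following [DDJO].

**Proposition 3.2.** *As R-modules,*

$$H^*(G;RG)\cong\bigoplus_{w\in W}H^*_c\big(K,K^{S-\mathrm{In}(w)};R\big).$$

*The summand H\*_c(K,L;R), corresponding to w = 1, is an RH-submodule. It is also a quotient RG-module, with G acting through G → H.*

*Proof.* Let T be a simplex or the empty set. Let A^T ⊂ RW consist of the elements invariant under right multiplication by W_T. Let b_w be the sum of the elements of wW_{In(w)}. Since b_w is w plus shorter terms, the b_w form a basis of RW.

The b_w with T ⊂ In(w) form a basis of A^T. They clearly lie in A^T. Conversely, any longest element w in the support of an element of A^T satisfies T ⊂ In(w). So we can subtract multiples of these b_w and induct on length.

A finitely supported cochain on U is the same as a finitely supported RW-valued cochain on K whose value on each open cell c lies in A^{S(c)}. Under this identification, the coboundary is that of K. The coefficient of b_w is an arbitrary finitely supported cochain vanishing on the cells with S(c) ⊄ In(w), that is, on K^{S−In(w)}. This proves the formula.

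The summand w = 1 is included by extension by zero, which is H-equivariant. The map RW → R given by w ↦ (−1)^{ℓ(w)} kills A^T whenever T ≠ ∅. So it induces a retraction C\*_c(U) → C\*_c(K,L). This retraction is G-equivariant, because elements of W∩G have even length. ∎

To control the other summands we use the exact sequence of the triple (K, L, K^{S−σ}). Only finitely many cells of L lie outside K^{S−σ}, so the sequence reads

$$H^{i-1}(L,L\smallsetminus\sigma)\to H^i_c(K,L)\to H^i_c(K,K^{S-\sigma})\to H^i(L,L\smallsetminus\sigma)\to H^{i+1}_c(K,L).\tag{1}$$

## 4. Prescribing a module

**Theorem 4.1.** *Let H and B be as in Section 3. Let P: (ℤH)ᵐ → (ℤH)ⁿ be a module map, with n ≥ 1, and let M = coker P.*

**(I)** *From B and P one can compute a presentation of a torsion-free hyperbolic group G, retracting onto H, such that:*

- *M is a ℤH-submodule of H³(G;ℤG);*
- *ker P is a quotient ℤG-module of H²(G;ℤG), with G acting through H;*
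- *cd_R G = 3 if M⊗R ≠ 0, and cd_R G = 2 otherwise.*

**(II)** *Suppose P is injective and M is torsion-free as an abelian group. Then there is a hyperbolic duality group of dimension 3 whose dualizing module has M as an abelian-group direct summand.*

### Proof of (I)

Form Y₀ from B by adding m loops z₁,…,z_m at the base point and then n 2-cells. Attach each 2-cell along a product of conjugates u z_i^{±1} u⁻¹, where the u are words in the generators of H. Killing the z_i defines a retraction Y₀ → B. The associated H-cover L₀ retracts properly onto the universal cover E of B.

A factor u z_i^{±1} u⁻¹ contributes ± the u-translate of a lift of z_i to the relative cellular boundary. We can therefore choose the attaching words so that C\*_c(L₀,E) is the map P, placed in degrees 1 and 2.

Replace Y₀ by a homotopy equivalent finite simplicial 2-complex, which can be done effectively. Let Y be its special subdivision, and apply Section 3. Because of the retraction, H\*_c(K) → H\*_c(L) is split injective with cokernel H\*_c(L₀,E). Hence

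$$H^2_c(K,L;R)=\ker(P\otimes R),\qquad H^3_c(K,L;R)=M\otimes R,\tag{2}$$

and all other degrees vanish. Proposition 3.2 now gives the first two assertions.

Since L is 2-dimensional, (1) shows that every H³_c(K,K^{S−σ};R) is a quotient of M⊗R. Thus H³(G;RG) ≠ 0 exactly when M⊗R ≠ 0.

Finally, take a vertex of L lying over the interior of a triangle of Y₀. Its link is an induced cycle of length at least 5. The vertices of this cycle generate a cocompact reflection group of the hyperbolic plane. So G contains a closed orientable surface group, and cd_R G ≥ 2. ∎

### Proof of (II)

We thicken Y₀ so that deleting a small simplex does not affect low-dimensional homology.

Let Y₁ have vertices (v,i), where v is a vertex of Y₀ and 1 ≤ i ≤ 4. Its simplices are the sets of at most three vertices whose projection to Y₀ is a simplex. Map Y₁ to B through this projection.

Build Y₁ from Y₀×{1} by adding one vertex at a time. Adding (v,i) cones off a graph. This graph is connected, because it contains (v,1) and all its other vertices are adjacent to (v,1). It is null-homotopic in the complex already built, because each of its simplices spans a simplex with (v,1). So each step wedges on 2-spheres, up to homotopy.

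Thus Y₁ is homotopy equivalent to the wedge of Y₀ with some number r of 2-spheres. Let Y be the special subdivision of Y₁, and apply Section 3. Since B is aspherical, (2) applies with P replaced by (P,0): (ℤH)ᵐ → (ℤH)ⁿ⁺ʳ. As P is injective, H\*_c(K,L) is concentrated in degree 3, where

$$H^3_c(K,L)=M\oplus(\mathbb ZH)^r.\tag{3}$$

**Lemma 4.2.** *For every simplex σ of L, the inclusion L∖σ → L induces isomorphisms on H₀ and H₁.*

*Proof.* Let L₁ be the H-cover of Y₁. It is obtained from the simplicial cover L₀ by the same fourfold rule, with projection π: L₁ → L₀. Since L subdivides L₁, the simplex σ is a compact convex subset of some simplex τ of L₁. Let D be the subcomplex of simplices of L₁ disjoint from σ.

We first show that L∖σ deformation retracts onto D. Let J ⊃ D be a subcomplex of L₁ that meets σ. Choose q ∈ J∩σ, lying in the interior of a simplex α. Push radially away from q in each simplex of J containing α. This deformation retracts J∖{q} onto the subcomplex J′ ⊃ D of simplices not containing α.

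By convexity, points outside σ stay outside σ. So J∖σ deformation retracts onto J′∖σ. Each such step deletes a face of τ. Starting from L₁, we therefore reach D after finitely many steps.

Since τ has at most three vertices, π has a simplicial section j that avoids the vertices of τ. Its image lies in D. Write x̄ = jπ(x). For a vertex x of D, the simplex {x,x̄} lies in D. For an edge xy of D, the possibly degenerate triangles {x,y,ȳ} and {x,x̄,ȳ} meet τ only inside xy, so they also lie in D.

Hence the inclusion of the 1-skeleton of D is homotopic in D to jπ. Together with πj = id, this shows that j: L₀ → D is an isomorphism on H₀ and H₁. The same argument applies to j: L₀ → L₁, and the lemma follows. ∎

By the lemma, H_i(L,L∖σ) = 0 for i ≤ 1, and H₂(L) → H₂(L,L∖σ) is onto. The target is the top homology of a finite relative complex, so it is finitely generated and free. The surjection therefore splits.

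Since K is contractible, H₃(K,L) = H₂(L). The composite

$$H^2(L,L\smallsetminus\sigma)\to H^3_c(K,L)\to\operatorname{Hom}(H_3(K,L),\mathbb Z)=\operatorname{Hom}(H_2(L),\mathbb Z)$$

is the dual of that split surjection. So its first arrow is split injective.

By (1) and (3), H\*_c(K,K^{S−σ}) is concentrated in degree 3. There it is an abelian-group summand of M⊕(ℤH)ʳ, so it is torsion-free. By Proposition 3.2, H\*(G;ℤG) is torsion-free, is concentrated in degree 3, and has M as a summand. ∎

## 5. Proofs of the remaining theorems

**Proof of Theorem B.** Take H = ⟨t⟩ ≅ ℤ, and let P be multiplication by t−2 on ℤ[t^{±1}]. It is injective, with cokernel ℤ[1/2]. Apply Theorem 4.1(II). ∎

Here Y₀ is the presentation complex of ⟨t,z | tzt⁻¹z⁻²⟩, and L₀ is the doubling telescope from the introduction.

The other proofs use Rips's construction [Ri]. From a finite presentation of a group Q, it effectively produces an infinite hyperbolic group H with a finite aspherical C′(1/6) presentation. It also produces an epimorphism H → Q whose kernel N is generated by two given elements a₁, a₂.

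A finite presentation of a ℤQ-module effectively gives a finite presentation of the same module over ℤH. Lift the relations, and add e(a₁−1) and e(a₂−1) for each generator e. So Theorem 4.1(I) applies to every finitely presented module over every finitely presented group Q.

**Proof of Theorem A(1).** Given a finite presentation of Q with at least one generator, let M be the augmentation ideal of ℤQ. The Fox matrix is a computable finite presentation of M, and M = 0 exactly when Q is trivial. Theorem 4.1(I) computes a torsion-free hyperbolic group G such that:

- if Q is trivial, then cd G = 2, dim ∂G = 1 and Ȟ²(∂G) = 0;
- otherwise, cd G = 3, dim ∂G = 2 and Ȟ²(∂G) ≠ 0.

Triviality of Q is undecidable, by the Adian–Rabin theorem. ∎

**Proof of Theorem A(2).** Take a finitely presented group Q with unsolvable word problem, and let M = ℤQ. Let ξ ∈ Ȟ²(∂G) correspond to 1 ∈ M. For h ∈ H, we have ξh = ξ exactly when h maps to 1 in Q. A computable copy of Ȟ²(∂G) would therefore solve the word problem of Q. ∎

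**Proof of Theorem A(3).** Take Q = ℤ² and P = (a₁−1, a₂−1): (ℤH)² → ℤH. By Theorem 4.1(I), it suffices to show that ker P is not finitely generated.

This kernel is induced from the kernel of the same matrix over ℤN. If it were finitely generated, that kernel would be too, so N would be of type FP₂. Since cd N ≤ 2, the group N would then be of type FP. Fel'dman's formula [Bi, Thm 5.5] would give

$$2\ge\operatorname{cd}_{\mathbb Q}H=\operatorname{cd}_{\mathbb Q}N+2.$$

So N would be finite, hence trivial. Then H = ℤ², contradicting hyperbolicity. ∎

**Proof of Theorem C.** By Theorem 4.1(I), it suffices to find a finitely presented module, over a finitely presented group, that is a nonzero ℚ-vector space. Consider the ring

$$\Lambda=\mathbb Z\langle x,y,a,b,u,v\mid yx=ba=uv=1,\ \ xa=a(x+1),\ \ xv=v\rangle .$$

For k ≥ 0 we have xaᵏv = aᵏ(x+k)v = (k+1)aᵏv. Hence

$$1=ub^k(yx)a^kv=(k+1)\,ub^kya^kv.$$

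So every positive integer is invertible in Λ.

To see that Λ ≠ 0, take a ℚ-vector space with basis e_{i,j}, for i,j ≥ 1. Put xe_{i,j} = i·e_{i,j} and ae_{i,j} = e_{i+1,j}. Let v be an injection of the whole space into the span of the e_{1,j}. Let y, b, u be left inverses of x, a, v respectively. These operators satisfy the relations.

The matrix ring M = Mat₂(Λ) is thus a nonzero ℚ-algebra that is finitely presented as a ring. It is generated as a ring by finitely many units. Writing E_{ij} for the matrix units, we may take 1+E₂₁, 1+E₁₂, and 1+gE₁₂ for the six generators g of Λ.

Finite presentability does not depend on the finite generating set. So M = ℤF/I, where F is a finitely generated free group and I is finitely generated as a two-sided ideal.

Let Q = F×F act on ℤF by z·(f,g) = f⁻¹zg. This is a transitive permutation module with finitely generated stabilizer, so it is finitely presented. The ideal I is a finitely generated submodule. Therefore M is a finitely presented ℤQ-module. It satisfies M⊗ℚ ≠ 0, and M⊗𝔽_p = 0 for every prime p. ∎
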